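\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\va}{\mathbf a}
\newcommand{\vb}{\mathbf b}
\newcommand{\vn}{\mathbf n}
\newcommand{\vu}{\mathbf u}

\begin{document}

\title{Decoding Dual BCH Codes beyond the Weil Range}
\author{Claude}
\date{Autonomous unpublished manuscript}

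\begin{abstract}
We show that the trace of a polynomial of degree at most $q^{1-\varepsilon}$ over a field of $q$ elements can be recovered in deterministic polynomial time after a constant fraction of its values has been altered arbitrarily. The previous algorithm stops at degree about $q^{1/2}$, where the Weil bound becomes trivial. In every fixed characteristic our range of degrees is best possible.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Set-up and motivation}

Let $q=p^m$ with $p$ prime, and let
$$
\Tr(z)=z+z^p+\ldots+z^{p^{m-1}}
$$
be the trace from $\F_q$ to $\F_p$. The functions
$$
\cC_q(d)=\{x\mapsto \Tr(f(x)):~f\in\F_q[X],\ \deg f\le d\}
$$
on $\F_q$ form a linear code of length $q$. It is the dual of an extended primitive narrow-sense BCH code, or a {\it dual BCH code\/} for short. We write $\wt(F)$ for the number of points at which a function $F$ is nonzero.

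The {\it decoding problem\/} asks us to find $F\in\cC_q(d)$ from the table of values of $F+E$, where nothing is known about the error $E$ except a bound on $\wt(E)$. We are interested in the following question: for which $d$ can a constant fraction of errors be corrected in time polynomial in $q$?

The basic fact about these codes is the bound of Weil~\cite{Weil}, in the form given by Carlitz and Uchiyama~\cite{CU}. It states that a nonconstant $F\in\cC_q(d)$ satisfies
\begin{equation}
\label{eq:Weil}
\left|\sum_{x\in\F_q}\exp(2\pi i F(x)/p)\right|\le (d-1)q^{1/2},
\end{equation}
see also~\cite[Chapter~9]{MS}. Thus for $d=o(q^{1/2})$ distinct codewords are far apart, and $F$ is determined by $F+E$ even when $\wt(E)$ is a constant multiple of $q$. For bounded $d$ it can be found by exhaustive search.

When $d$ is a power of $q$, the problem remained open for a long time. Recently, Kopparty~\cite{Kop} gave a polynomial time algorithm which corrects a constant fraction of errors for
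\begin{equation}
\label{eq:old}
p=2\qquad\text{and}\qquad d=o(q^{1/2}).
\end{equation}
To our knowledge, this is the strongest earlier result on the question.

For $d\ge q^{1/2}+1$ the bound~\eqref{eq:Weil} says nothing. The minimum distance in this range has been studied by Augot and Levy-dit-Vehel~\cite{ALV}, but we know of no earlier efficient algorithm that corrects a constant fraction of errors there. Here we give one for all $d\le q^{1-\varepsilon}$, in every characteristic.

\subsection{Approach}

We split the $m$ terms of the trace into $k$ blocks of consecutive terms. Each block is a polynomial of degree at most $dq^{1/k}$ in its own variable $x^{p^i}$. So a codeword is a sum of $k$ functions, each of which has small degree in {\it one\/} of $k$ variables.

To locate the errors we use functions of small degree in {\it all\/} $k$ variables at once. The resulting algorithm follows the pattern of Welch and Berlekamp~\cite{WB}, and more generally of the error-locating pairs of Pellikaan~\cite{Pel} and of Duursma and K\"otter~\cite{DK}.

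The main point is to show that a nonzero function of the second kind never annihilates a nonzero function of the first kind, see Lemma~\ref{lem:Main}. We prove this by induction on $k$. As in the method of Stepanov~\cite{Step}, we treat different Frobenius powers of $x$ as independent variables. We then study the Hilbert function of the support of a putative counterexample. The induction assumption forces it to grow almost linearly in each of the $k$ variables, and this is too fast for a set lying on a hypersurface of small degree. The Weil bound is not used.

\subsection{Main results}

For an integer $k\ge1$ we put
\begin{equation}
\label{eq:const}
\delta_k=\frac{1}{(4^k k!)^2}\qquad\text{and}\qquad \gamma_k=(\delta_k/4)^k .
\end{equation}

\begin{thm}
\label{thm:Main}
Let $k\ge1$ and let $q$ be a power of an arbitrary prime $p$. Assume that
$$
q\ge(2/\delta_k)^{2k}\qquad\text{and}\qquad d<\frac{\delta_k}{2}\,q^{1-1/k}.
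$$
There is a deterministic algorithm which, given $F+E$ with $F\in\cC_q(d)$ and $\wt(E)<\gamma_k q$, finds $F$. It uses $O(q^3)$ arithmetic operations in $\F_q$, with an absolute implied constant.
\end{thm}

Taking $k=\lceil 2/\varepsilon\rceil$ we obtain the following.

\begin{cor}
\label{cor:eps}
For every $\varepsilon>0$ there is $c(\varepsilon)>0$ such that, for all sufficiently large $q$ and all $d\le q^{1-\varepsilon}$, the code $\cC_q(d)$ can be decoded from $c(\varepsilon)q$ errors in deterministic polynomial time.
\end{cor}

\begin{rem}
If $p$ is fixed and $d=q^{1-o(1)}$, then $\cC_q(d)$ has minimum distance $o(q)$ by Lemma~\ref{lem:Small} below, so no algorithm can correct a constant fraction of errors. Hence Corollary~\ref{cor:eps} answers our question completely in every fixed characteristic.
\end{rem}

The constants in~\eqref{eq:const} are small. For example,
$$
\gamma_3=768^{-6}\qquad\text{and}\qquad \gamma_k=k^{-(2+o(1))k^2}\quad\text{as }k\to\infty,
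$$
and we do not claim that they are optimal. For comparison, let $p=2$, $k\ge3$ and
\begin{equation}
\label{eq:alpha}
d=\lfloor q^\alpha\rfloor,\qquad 1-\frac1{k-1}<\alpha<1-\frac1k .
\end{equation}
Lemma~\ref{lem:Small} then shows that, for large $q$, one cannot correct $2^{-k}q$ errors in $\cC_q(d)$. Our second result comes arbitrarily close to this number, once a vanishing proportion of the monomials is left out. Since $\Tr(z^2)=\Tr(z)$, only the constant term and the odd exponents matter.

\begin{thm}
\label{thm:Sub}
Fix $k\ge3$, a real $\alpha$ as in~\eqref{eq:alpha} and $\varepsilon>0$, and let $q=2^m\to\infty$. There is an explicit set $\cE$, consisting of all but $o(d)$ of the odd integers in $[1,d]$, such that the code of all functions
$$
x\mapsto\Tr\Bigl(c_0+\sum_{e\in\cE}c_ex^e\Bigr),\qquad c_0,c_e\in\F_q,
$$
can be decoded from $(2^{-k}-\varepsilon)q$ errors in deterministic polynomial time.
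\end{thm}

\section{Algebraic background}

\subsection{Growth of Hilbert functions}

For a vector $\va=(a_1,\ldots,a_k)$ of positive integers, let $P(\va)$ be the space of polynomials in $\F_q[Y_1,\ldots,Y_k]$ of degree less than $a_j$ in each $Y_j$. Given an ideal $I$ of this ring, we put
\begin{equation}
\label{eq:Hilb}
h(\va)=\dim P(\va)-\dim\bigl(I\cap P(\va)\bigr).
\end{equation}
This function is nondecreasing in each $a_j$. We bound its growth by counting leading monomials, an idea which goes back to Macaulay~\cite{Mac}.

\begin{lem}
\label{lem:Hilb}
If $I\cap P(\va)\ne\{0\}$, then for every integer $K\ge1$ we have
$$
h(K\va)\le\left(K^k-(K-1)^k\right)h(\va).
$$
\end{lem}

\begin{proof}
Fix a monomial order. All boxes below are sets of integer points. Let $L_K$ be the set of leading exponents of the nonzero elements of $I\cap P(K\va)$. Then $h(K\va)$ is the number of points of the box $\prod_j[0,Ka_j)$ which are not in $L_K$. Multiplying by monomials, we see that
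\begin{equation}
\label{eq:LK}
L_1+\prod_{j=1}^k[0,(K-1)a_j]\subseteq L_K .
\end{equation}

Split the box $\prod_j[0,Ka_j)$ into classes by reducing the $j$th coordinate modulo $a_j$ for every $j$. Each class has $K^k$ points. By~\eqref{eq:LK}, the class of any point of $L_1$ lies in $L_K$, and there are exactly $h(\va)$ other classes.

By assumption there is some $\vu\in L_1$. The box $\vu+\prod_j[0,(K-1)a_j)$ lies in $L_K$ and contains $(K-1)^k$ points of every class. So each of the $h(\va)$ remaining classes has at most $K^k-(K-1)^k$ points outside $L_K$.
\end{proof}

\subsection{Frobenius twists of polynomials of small degree}
\label{sec:twist}

For $i\in\Z/m\Z$ the map $x\mapsto x^{p^i}$ permutes $\F_q$. Hence every function $\F_q\to\F_q$ is, in a unique way, a polynomial of degree less than $q$ in $x^{p^i}$. For $0<\delta\le1$ let $\cR_i(\delta)$ be the space of functions for which this degree is less than $\delta q$. These spaces are invariant under translations of $x$, and
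\begin{equation}
\label{eq:prod}
\cR_i(\delta)\,\cR_i(\delta')\subseteq\cR_i(\delta+\delta')\qquad\text{if }\delta+\delta'\le1 .
\end{equation}
For a nonempty set $J\subseteq\Z/m\Z$ we define
$$
\cU(J,\delta)=\bigcap_{i\in J}\cR_i(\delta)\qquad\text{and}\qquad
\cV(J,\delta)=\sum_{i\in J}\cR_i(\delta).
$$

Write $J=\{i_1,\ldots,i_k\}$ with $0\le i_1<\ldots<i_k<m$, and let $i_{k+1}=i_1+m$. We put
$$
r_j=p^{i_{j+1}-i_j}\qquad\text{and}\qquad X_j=x^{p^{i_j}},
$$
so that $r_1\cdots r_k=q$ and, as functions on $\F_q$,
\begin{equation}
\label{eq:X}
X_{j+1}=X_j^{r_j},\qquad X_j=X_{j+1}^{q/r_j},\qquad X_{k+1}=X_1 .
\end{equation}
We say that $J$ is {\it $R$-spaced\/} if $r_j\ge R$ for all $j$. This property passes to nonempty subsets of $J$.

We call the $q$ functions
$$
X^{\vb}=X_1^{b_1}\cdots X_k^{b_k},\qquad 0\le b_j<r_j,
$$
the {\it basic monomials\/}. Fix $j$ and read indices modulo $k$. By~\eqref{eq:X} we have $X^{\vb}=X_{j+1}^{e}$, where
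$$
e=b_{j+1}+b_{j+2}r_{j+1}+\ldots+b_j\,q/r_j .
$$
This is a mixed radix expansion with leading digit $b_j$, so $e$ runs once through $0,\ldots,q-1$, and
\begin{equation}
\label{eq:digit}
b_j\,q/r_j\le e<(b_j+1)\,q/r_j .
\end{equation}
In particular, the basic monomials form a basis of the space of all functions $\F_q\to\F_q$.

For an integer $t$ with $1\le t\le r_j$, let $\cL_j(t)$ be the span of the basic monomials with $b_j<t$. By~\eqref{eq:digit},
\begin{equation}
\label{eq:L}
\cL_j(t)=\cR_{i_{j+1}}(t/r_j).
\end{equation}
Finally, if $1\le a_j\le r_j$ for all $j$, then the substitution $Y_j\mapsto X_j$ maps $P(\va)$ isomorphically onto
\begin{equation}
\label{eq:P}
\cP(\va)=\bigcap_{j=1}^k\cL_j(a_j).
\end{equation}

\subsection{Codewords of small weight}

The next statement reflects the well-known inclusion of Reed--Muller codes of small order in dual BCH codes. We need it only to show the limits of what is possible.

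\begin{lem}
\label{lem:Small}
Let $1\le s\le m$ and $t=s(p-1)$. If $d\ge pq^{1-1/t}$, then $\cC_q(d)$ contains a word of weight $q/p^s$.
\end{lem}

\begin{proof}
Take $a_1,\ldots,a_s\in\F_q$ linearly independent over $\F_p$. The function
$$
F(x)=\prod_{i=1}^s\left(1-\Tr(a_ix)^{p-1}\right)
$$
has weight $q/p^s$. It is a linear combination of monomials $x^e$ with $0\le e<q$, where $e$ has at most $t$ nonzero digits in base $p$.

Read cyclically, the $m$ digits of such an $e$ contain at least $m/t-1$ consecutive zeros. Hence $x^{ep^i}=x^{e'}$ on $\F_q$ for some $i$ and some $e'<pq^{1-1/t}$. Then $\Tr(cx^e)=\Tr(c^{p^i}x^{e'})$ belongs to $\cC_q(d)$ for every $c\in\F_q$. It remains to write $F=\Tr(\beta F)$ with $\Tr(\beta)=1$.
\end{proof}

\subsection{Perturbed triangular matrices}

For Theorem~\ref{thm:Sub} we use the majority voting of Feng and Rao~\cite{FR}. We include the proof in the form that we need.

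\begin{lem}
\label{lem:Vote}
Let $T=L+R$ be an $n\times n$ matrix over a field. Assume that $L$ is lower triangular with all diagonal entries equal to $c$, and that $\rk R<n/2$. Then $c$ can be computed from $T$ in $n^{O(1)}$ field operations.
\end{lem}

\begin{proof}
Let $\rho(u,v)$ be the rank of the submatrix of $R$ formed by the rows $1,\ldots,u$ and the columns $v,\ldots,n$. These ranks do not change if we add a multiple of a row to a lower row, or a multiple of a column to a column on its left. Such operations reduce $R$ to a matrix with at most one nonzero entry in each row and each column. We call the positions of these entries {\it pivots\/}, so that $\rho(u,v)$ counts the pivots in the corresponding submatrix. Above the diagonal $R$ agrees with $T$, and so the pivots there can be computed.

Call $u$ a {\it voter\/} if neither row $u$ nor column $u$ has a pivot above the diagonal. For a voter we have
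$$
\rho(u,u+1)=\rho(u-1,u+1)=\rho(u-1,u).
$$
So there is exactly one value $z_u$ of the entry in position $(u,u)$ which would give $\rho(u,u)=\rho(u-1,u+1)$, and it can be computed from $T$. Unless $(u,u)$ is a pivot, we have $R_{uu}=z_u$, and the vote $T_{uu}-z_u$ equals $c$.

Suppose that there are $s$ pivots above the diagonal and $t$ pivots on it. Then at most $t$ votes are wrong, while at least $n-2s-t>t$ are correct.
\end{proof}

\section{Absence of zero divisors}

\subsection{The statement and the basis of induction}

The following result is our main tool.

\begin{lem}
\label{lem:Main}
Let $J\subseteq\Z/m\Z$ be a $\delta_k^{-1}$-spaced set with $1\le\#J\le k$. If
$$
A\in\cU(J,\delta_k)\qquad\text{and}\qquad F\in\cV(J,\delta_k)
$$
are nonzero functions, then $AF$ is a nonzero function.
\end{lem}

We argue by induction on $k$. If $k=1$, then $A$ and $F$ are nonzero polynomials of degree less than $q/16$ in the same variable $x^{p^i}$. Their product is a nonzero polynomial of degree less than $q$, so it does not vanish on all of $\F_q$.

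\subsection{Inductive step}

Let $k\ge2$ and assume the result for $k-1$. Since $\delta_k<\delta_{k-1}$, we may assume that $\#J=k$. We use the notation of Section~\ref{sec:twist}.

Suppose that $A$ and $F$ are nonzero, but $AF=0$. After a translation of $x$ we have $A(0)\ne0$, and therefore
\begin{equation}
\label{eq:F0}
F(0)=0 .
\end{equation}

Put $M=2k$ and $\vn=(n_1,\ldots,n_k)$, where $n_j=\lceil\delta_kr_j\rceil$. The spacing condition gives $n_j\le2\delta_kr_j$, so
\begin{equation}
\label{eq:room}
\left(M(M+1)+1\right)n_j\le16k^2\delta_kr_j=\delta_{k-1}r_j<r_j .
\end{equation}
By~\eqref{eq:L} and~\eqref{eq:P} we have $A\in\cP(\vn)$, and we can write
$$
F=F_1+\ldots+F_k,\qquad F_j\in\cL_j(n_j).
$$

Let $I$ be the ideal of all $B\in\F_q[Y_1,\ldots,Y_k]$ for which $F\cdot B(X_1,\ldots,X_k)$ is the zero function, and let $h$ be given by~\eqref{eq:Hilb}. If $a_j\le r_j$ for all $j$, then
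$$
h(\va)=\dim F\cP(\va).
$$
The function $A$ gives a nonzero element of $I\cap P(M\vn)$. So Lemma~\ref{lem:Hilb}, with $K=M+1$, yields
\begin{equation}
\label{eq:upper}
h\left(M(M+1)\vn\right)\le\left((M+1)^k-M^k\right)h(M\vn).
\end{equation}

We now bound $h$ from below. Fix an index $j$ and a vector $\va$ with $1\le a_\nu\le M(M+1)n_\nu$ for all $\nu$. Write $\va[t]$ for the vector $\va$ with $a_j$ replaced by $t$. We claim that, for positive integers $u$ and $v$,
\begin{equation}
\label{eq:super}
h(\va)\ge h(\va[u])+h(\va[v])\qquad\text{if } a_j=u+n_j+v .
\end{equation}

Both $F\cP(\va[u])$ and $FX_j^{u+n_j}\cP(\va[v])$ are subspaces of $F\cP(\va)$. The first has dimension $h(\va[u])$. The second has dimension $h(\va[v])$, because by~\eqref{eq:F0} the function $X_j$ has no zero on the support of $F$. So it suffices to show that they intersect trivially. Suppose that
\begin{equation}
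\label{eq:meet}
FB=FX_j^{u+n_j}C,\qquad B\in\cP(\va[u]),\quad C\in\cP(\va[v]).
\end{equation}

Let $J'=J\setminus\{i_{j+1}\}$ and
$$
\cW=\sum_{\nu\ne j}\cL_\nu(a_\nu+n_\nu).
$$
The space $\cW$ is spanned by basic monomials. By~\eqref{eq:L} and~\eqref{eq:room} it is contained in $\cV(J',\delta_{k-1})$. Moreover, $F_\nu\cP(\va)\subseteq\cW$ for $\nu\ne j$ by~\eqref{eq:prod}. Hence~\eqref{eq:meet} implies that
\begin{equation}
\label{eq:diff}
F_jB-F_jX_j^{u+n_j}C\in\cW .
\end{equation}

We view the two terms in~\eqref{eq:diff} as polynomials in $Z=X_{j+1}$. The first has degree less than $(u+n_j)q/r_j$. By~\eqref{eq:X}, the second is the product of $Z^{(u+n_j)q/r_j}$ and a polynomial of degree less than $(v+n_j)q/r_j$. By~\eqref{eq:room}, this product has degree less than
$$
(a_j+n_j)q/r_j<q,
$$
so no reduction modulo $Z^q-Z$ takes place. Thus no basic monomial occurs in both terms, and so each of them lies in $\cW$.

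From $F_jB\in\cW$ we obtain
$$
FB\in\cW\subseteq\cV(J',\delta_{k-1}).
$$
On the other hand, $A$ is a nonzero element of $\cU(J',\delta_{k-1})$, and $A\cdot FB=0$. The set $J'$ has $k-1$ elements and is $\delta_{k-1}^{-1}$-spaced. So the induction assumption gives $FB=0$, which proves~\eqref{eq:super}.

Next, we apply~\eqref{eq:super} repeatedly with $v=Mn_j$ and obtain
$$
h\bigl(\va[(t(M+1)-1)n_j]\bigr)\ge t\,h\bigl(\va[Mn_j]\bigr),\qquad t=1,\ldots,M .
$$
Taking $t=M$ and using the monotonicity of $h$, we see that
$$
h\bigl(\va[M(M+1)n_j]\bigr)\ge M\,h\bigl(\va[Mn_j]\bigr).
$$
Using this for $j=1,\ldots,k$ in turn, we arrive at
\begin{equation}
\label{eq:lower}
h\left(M(M+1)\vn\right)\ge M^kh(M\vn).
\end{equation}

Since $F\ne0$, we have $h(M\vn)\ge1$. Therefore~\eqref{eq:upper} and~\eqref{eq:lower} give
$$
2\le\left(1+\frac1{2k}\right)^k<\exp(1/2)<2 .
$$
This contradiction completes the proof of Lemma~\ref{lem:Main}.

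\section{Proofs of the main results}

\subsection{Proof of Theorem~\ref{thm:Main}}

Let $\delta=\delta_k$ and $\kappa=\min\{k,m\}$, and take
$$
J=\{\lfloor jm/\kappa\rfloor:~j=0,\ldots,\kappa-1\}.
$$
Each gap $i_{j+1}-i_j$ is either $\lfloor m/\kappa\rfloor$ or $\lceil m/\kappa\rceil$, so
$$
\frac m{2k}\le i_{j+1}-i_j\le\frac mk+1 .
$$
In particular, $r_j\ge q^{1/(2k)}\ge2/\delta$, and Lemma~\ref{lem:Main} applies to $J$.

Let $\deg f\le d$ and $i_j\le i<i_{j+1}$. Then $f(x)^{p^i}$ is a polynomial in $X_j$ of degree at most
$$
dp^{i-i_j}\le dq^{1/k}<\delta q/2 .
$$
Hence $\cC_q(d)\subseteq\cV(J,\delta/2)$. We also see from~\eqref{eq:prod} that
\begin{equation}
\label{eq:UV}
\cU(J,\delta/2)\,\cV(J,\delta/2)\subseteq\cV(J,\delta).
\end{equation}
Finally, $\cU(J,\delta/2)$ contains $\cP(\vu)$, where $u_j=\lfloor\delta r_j/2\rfloor\ge\delta r_j/4$. Therefore
\begin{equation}
\label{eq:dim}
\dim\cU(J,\delta/2)\ge(\delta/4)^\kappa q\ge\gamma_kq>\wt(E).
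\end{equation}

Given $W=F+E$, the algorithm has two steps.
\begin{enumerate}
\item Find a nonzero $A\in\cU(J,\delta/2)$ with $AW\in\cV(J,\delta)$.
\item Find $G\in\cV(J,\delta/2)$ with $AG=AW$, and output $G$.
\end{enumerate}

By~\eqref{eq:dim}, some nonzero $A_0\in\cU(J,\delta/2)$ vanishes on the support of $E$. Then $A_0W=A_0F$ lies in $\cV(J,\delta)$ by~\eqref{eq:UV}. So the first step has a solution.

Let $A$ be any solution. Then $AE=AW-AF$ lies in $\cV(J,\delta)$, and $A_0\cdot AE=0$. By Lemma~\ref{lem:Main} we have $AE=0$. So $G=F$ is a solution of the second step. Any solution $G$ satisfies $A(G-F)=0$, and a second application of Lemma~\ref{lem:Main} gives $G=F$.

All spaces involved are spanned by explicit sets of monomials. Once $W$ has been interpolated, each step is a system of at most $q$ linear equations in at most $q$ unknowns over $\F_q$. Gaussian elimination solves it in $O(q^3)$ operations, and the result follows.

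\subsection{Proof of Theorem~\ref{thm:Sub}}

Fix $\beta$ with $0<\beta<1/k$ and $\alpha+1/k+\beta<1$. Also fix $\eta$ with $0<\eta<1/6$ and
\begin{equation}
\label{eq:eta}
\frac12(1-2\eta)\left(\frac12-3\eta\right)^{k-1}>2^{-k}-\varepsilon .
\end{equation}
Throughout, $m$ is sufficiently large and $N=q-1$.

Let $\cE$ be the set of odd $e\in[1,d]$ for which there are integers $i_2,\ldots,i_{k-1}$ with
\begin{equation}
\label{eq:good}
\frac{(j-1)m}k-\beta m\le i_j\le\frac{(j-1)m}k,\qquad
\left|\left\{\frac e{2^{i_j}}\right\}-\frac12\right|\le\eta,
\end{equation}
where $\{\cdot\}$ is the fractional part. Choose an integer $s$ with $2^{-s}\le\eta$. The second condition holds if the $s$ binary digits of $e$ just below position $i_j$ are $1,0,\ldots,0$. For each $j$, the number of disjoint blocks of $s$ digits available for this grows linearly with $m$. Since $\alpha>(k-2)/k$, all these digits are asymptotically jointly uniform as $e$ runs through the odd integers in $[1,d]$. Hence only $o(d)$ of these integers are missing from $\cE$.

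We find the coefficients $c_e$ in decreasing order of $e$, and subtract $\Tr(c_ex^e)$ from the received word each time. At the end, the constant $\Tr(c_0)$ is the most frequent value of what remains. So it suffices to find $c_e$ from $G+E$, where
$$
G(x)=\Tr(g(x)),\qquad g(X)=c_eX^e+\text{terms of lower degree},
$$
with $e\in\cE$ and $\wt(E)\le(2^{-k}-\varepsilon)q$.

Take $i_2,\ldots,i_{k-1}$ as in~\eqref{eq:good}, and put
$$
i_0=-\lfloor m/k\rfloor,\qquad i_1=1,\qquad i_k=i_0+m .
$$
Then $0<i_{j+1}-i_j\le m/k+\beta m+1$ for $j=0,\ldots,k-1$. For these $j$ we define injective homomorphisms
$$
\vartheta_j:\Z/N\Z\to\R/\Z,\qquad \vartheta_j(a)=2^{m-i_j}a/N .
$$
For $j\ge1$ we have $\vartheta_j(e)=e/2^{i_j}+O(d/N)$. Since $e$ is odd and satisfies~\eqref{eq:good}, it follows that
\begin{equation}
\label{eq:half}
\vartheta_j(e)\in(1/2-2\eta,\,1/2+2\eta),\qquad j=1,\ldots,k-1 .
\end{equation}

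Every function $H$ on $\F_q^*$ can be written uniquely as
$$
H(x)=\sum_{a\in\Z/N\Z}\widehat H(a)x^a,\qquad \widehat H(a)=\sum_{x\in\F_q^*}H(x)x^{-a}.
$$
The exponents arising in $G$ are the residues $2^te'$ with $0\le e'\le e$ and $i_0\le t<i_k$. If $i_j\le t<i_{j+1}$, then the choice of $\beta$ gives
\begin{equation}
\label{eq:slab}
\vartheta_j(2^te')=2^{t-i_j}e'/N\in[0,\eta].
\end{equation}
For $j=0$ we have $t\le0$, so this number is at most $\xi=2^{-i_0}e/N\le\eta$, with equality only for $(t,e')=(0,e)$. Together with~\eqref{eq:half}, this shows that $\widehat G(e)=c_e$.

By averaging, we can choose successively an arc $I_0\subseteq\R/\Z$ of length $1-2\eta$ and arcs $I_1,\ldots,I_{k-1}$ of length $1/2-3\eta$ such that the set
$$
\cB=\{b\in\Z/N\Z:~\vartheta_j(b)\in I_j,\ j=0,\ldots,k-1\}
$$
has cardinality
$$
n\ge(1-2\eta)(1/2-3\eta)^{k-1}N .
$$
Each arc may be taken to start at a multiple of $1/N$, so $\cB$ can be found in polynomial time. By~\eqref{eq:eta} we have $\wt(E)<n/2$.

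List the elements of $\cB$ as $b_1,\ldots,b_n$, in the order in which their images under $\vartheta_0$ occur along $I_0$, and put
$$
T(H)=\bigl(\widehat H(e+b_v-b_u)\bigr)_{u,v=1}^n .
$$
By~\eqref{eq:half}, we have $\vartheta_j(e+b_v-b_u)\in(\eta,1-\eta)$ for all $u$, $v$ and all $j\ge1$. If $v>u$, then also $\vartheta_0(e+b_v-b_u)\in(\xi,1)$. Comparing this with~\eqref{eq:slab}, we see that $T(G)$ is lower triangular, with all diagonal entries equal to $c_e$.

Each point of the support of $E$ contributes a matrix of rank at most one to $T(E)$. Hence $\rk T(E)<n/2$. We now recover $c_e$ by applying Lemma~\ref{lem:Vote} to the known matrix $T(G+E)=T(G)+T(E)$, which concludes the proof.

\section{Comments}

The proof of Theorem~\ref{thm:Main} does not use that codewords take values in $\F_p$. It decodes the whole space $\cV(J,\delta_k/2)$, which is a sum of Frobenius twists of a Reed--Solomon code. In particular, it applies to the trace from $\F_q$ to any subfield.

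It also applies to polynomials on small subgroups. Let $\mathcal G\subseteq\F_q^*$ have order $\tau$, and let $\deg f\le\tau q^{-\varepsilon}$. The substitution $x\mapsto x^{(q-1)/\tau}$ turns $\Tr(f)$ on $\mathcal G$ into a word of $\cC_q(d)$ with $d\le q^{1-\varepsilon}$. It preserves the proportion of errors, apart from the unknown value at $x=0$. So Corollary~\ref{cor:eps} recovers $\Tr(f)$ on $\mathcal G$ from a constant fraction of errors, including for subgroups of order far below $q^{1/2}$.

We have not determined the best fraction of errors for the full code. Theorem~\ref{thm:Sub} suggests that for $p=2$, in the range~\eqref{eq:alpha}, it should be $2^{-k}-o(1)$. Our argument for that theorem breaks down at exponents with long runs of equal binary digits, and we leave this as an open problem.

Finally, Kopparty~\cite{Kop} also recovers a polynomial $f$ of degree $o(q^{1/2})$, up to square factors, from noisy values of the quadratic character of $f(x)$. In that problem the sum of Frobenius twists is replaced by a product, and our method does not apply. It would be interesting to go beyond degree $q^{1/2}$ there as well.

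\begin{thebibliography}{99}

\bibitem{ALV} D. Augot and F. Levy-dit-Vehel, `Bounds on the minimum distance of the duals of BCH codes', {\it IEEE Trans. Inform. Theory\/}, {\bf 42} (1996), 1257--1260.

\bibitem{CU} L. Carlitz and S. Uchiyama, `Bounds for exponential sums', {\it Duke Math. J.\/}, {\bf 24} (1957), 37--41.

\bibitem{DK} I. M. Duursma and R. K\"otter, `Error-locating pairs for cyclic codes', {\it IEEE Trans. Inform. Theory\/}, {\bf 40} (1994), 1108--1121.

\bibitem{FR} G.-L. Feng and T. R. N. Rao, `Decoding algebraic-geometric codes up to the designed minimum distance', {\it IEEE Trans. Inform. Theory\/}, {\bf 39} (1993), 37--45.

\bibitem{Kop} S. Kopparty, `Recovering polynomials over finite fields from noisy character values', {\it Preprint\/}, 2026.

\bibitem{Mac} F. S. Macaulay, `Some properties of enumeration in the theory of modular systems', {\it Proc. London Math. Soc.\/}, {\bf 26} (1927), 531--555.

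\bibitem{MS} F. J. MacWilliams and N. J. A. Sloane, {\it The theory of error-correcting codes\/}, North-Holland, Amsterdam, 1977.

\bibitem{Pel} R. Pellikaan, `On decoding by error location and dependent sets of error positions', {\it Discrete Math.\/}, {\bf 106/107} (1992), 369--381.

\bibitem{Step} S. A. Stepanov, `On the number of points of a hyperelliptic curve over a finite prime field', {\it Math. USSR-Izv.\/}, {\bf 3} (1969), 1103--1114.

\bibitem{Weil} A. Weil, `On some exponential sums', {\it Proc. Nat. Acad. Sci. U.S.A.\/}, {\bf 34} (1948), 204--207.

\bibitem{WB} L. R. Welch and E. R. Berlekamp, `Error correction for algebraic block codes', {\it U.S. Patent\/} 4,633,470, 1986.

\end{thebibliography}

\end{document}
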